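\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{define}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\allowdisplaybreaks \numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\centerline{\Large\bf Finite time blow-up for the 2D resistive}
\smallskip
\centerline{\Large\bf magnetohydrodynamic equations}
\smallskip
\centerline{\Large\bf in a critical Besov space}

\bigskip\bigskip
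\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract:}~~We study the two-dimensional (2D) incompressible magnetohydrodynamic (MHD) equations with Laplacian magnetic diffusion, no viscosity and no forcing. We construct arbitrarily small, compactly supported data, with smooth magnetic field and with velocity in $B^{1}_{\infty,1}$, for which the vorticity becomes unbounded in finite time. In this class the system is locally well-posed and the 2D Euler equations are globally well-posed. It follows that the vorticity of smooth solutions obeys no global \emph{a priori} bound in terms of the critical norm of the data. Whether a solution with smooth data can blow up remains open.

\vskip 1mm
{\bf AMS Subject Classification 2020:}\quad 35Q35; 35B44; 76W05; 76B03.

\vskip .3in
\section{Introduction and main results}

The 2D resistive MHD equations read
\begin{equation}\label{MHD}
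\left\{\aligned
&\partial_{t}u+(u\cdot\nabla)u+\nabla p=(b\cdot\nabla) b,\qquad x\in\R^{2},\ t>0,\\
&\partial_{t}b+(u\cdot\nabla)b-\Delta b=(b\cdot\nabla)u,\\
&\nabla\cdot u=\nabla\cdot b=0,\qquad (u,b)|_{t=0}=(u_0,b_0).
\endaligned\right.
\end{equation}
The unknowns are the velocity $u$, the magnetic field $b$ and the pressure $p$ of a conducting fluid whose viscosity is negligible compared with its resistivity. The vorticity $\omega=\nabla^\perp\cdot u$ and the current $j=\nabla^\perp\cdot b$ satisfy
\begin{equation}\label{vort}
\partial_t\omega+u\cdot\nabla\omega=b\cdot\nabla j .
\end{equation}

Global regularity for \eqref{MHD} is a long-standing problem. The solution is bounded in $H^1$ \cite{CW,LZ}. What is missing is a bound for $\|\omega\|_{L^\infty}$, or for $\int_0^t\|\nabla j\|_{L^\infty}$. Very little additional dissipation supplies such a bound. It is enough to replace $-\Delta$ by $(-\Delta)^\beta$ with $\beta>1$ \cite{CWY,JZ}, or to add a viscosity $(-\Delta)^\alpha$ with $\alpha>0$ \cite{Fan}, and logarithms can replace the powers \cite{Ag,Ye,YZ}. Deng, Ye, Yuan and Zhao \cite{DYYZ} showed that for $\alpha>0$ the magnetic diffusion may even be logarithmically weaker than the Laplacian, and they derived further \emph{a priori} bounds for $\alpha=0$. For \eqref{MHD} itself, small solutions on the torus are global \cite{WeiZ}, and regularity criteria are known \cite{WZZ}. Ye and Yin \cite{YY} proved local well-posedness in the critical spaces $B^{1+2/p}_{p,1}\times B^{2/p}_{p,1}$, $1\le p\le\infty$. When $b=0$, these solutions are global by the theorems of Vishik \cite{Vi} and Hmidi and Keraani \cite{HK}.

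The known negative results concern merely bounded vorticity, where there is no local theory. At small scales the right side of \eqref{vort} behaves like a double Riesz transform of $\omega$ (see \cite{YZ}). The Euler equations with such a term are mildly \cite{EM}, and in fact strongly \cite{ES}, ill-posed in $L^\infty$. Wu and Zhao \cite{WZ} proved mild ill-posedness for \eqref{MHD}. These are short time results, and the growth found in \cite{ES} is consistent with global regularity.

We show that the local solutions of \eqref{MHD} are not always global.

\begin{thm}\label{Th1}
Let $\varepsilon>0$ and $s\geq0$. There exist divergence-free, compactly supported fields $u_0\in B^1_{\infty,1}(\R^2)$ and $b_0\in C_c^\infty(\R^2)$, with $u_0$ smooth outside one point and
$$\|u_0\|_{B^1_{\infty,1}}+\|u_0\|_{H^1}+\|b_0\|_{H^s}\le\varepsilon,$$
and a time $T_*\in(0,\infty)$ with the following properties. System \eqref{MHD} has a unique solution such that, for every $T<T_*$,
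$$u\in C([0,T];B^1_{\infty,1}\cap H^1),\qquad b\in C([0,T];L^\infty\cap H^1)\cap L^1(0,T;B^2_{\infty,1}).$$
This solution satisfies
$$\limsup_{t\to T_*}\,(T_*-t)^2\|\omega(t)\|_{L^\infty}>0,\qquad
\int_0^{T_*}\|\omega\|_{L^\infty}\,dt=\int_0^{T_*}\|\nabla j\|_{L^\infty}\,dt=\infty .$$
\end{thm}

\begin{rem}
To our knowledge this is the first finite time singularity for \eqref{MHD} in a class where the system is locally well-posed. With the same $u_0$ and with $b_0=0$ the solution is global. Thus a small, smooth, diffusing magnetic field destroys the global theory of the 2D Euler equations in $B^1_{\infty,1}$.
\end{rem}

\begin{rem}
The velocity $u_0$ is $C^1$, but we obtain no H\"older continuity for $\nabla u_0$. Theorem \ref{Th1} does not decide global regularity for data in $H^s$ with $s>2$.
\end{rem}

The construction does restrict the estimates that smooth solutions can satisfy.

\begin{thm}\label{Th2}
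Let $u_0,b_0,T_*$ be as constructed in Theorem \ref{Th1}. There are divergence-free $u_0^n\in C_c^\infty$, supported in a fixed ball and converging to $u_0$ in $B^1_{\infty,1}$, such that the solutions with data $(u_0^n,b_0)$ are smooth on $[0,T_*]$ and
$$\int_0^{T_*}\|\omega^n\|_{L^\infty}\,dt\to\infty,\qquad \int_0^{T_*}\|\nabla j^n\|_{L^\infty}\,dt\to\infty .$$
\end{thm}

Here is the idea. Let $L(t)$ and $B(t)$ be the values of $\nabla u$ and $b$ along a particle path. A perturbation $w$ at a very small scale around the particle, with vorticity $\theta$, obeys
\begin{equation}\label{model}
\partial_t\theta+(Lx+w)\cdot\nabla\theta=-(B\cdot\nabla)^2\Delta^{-1}\theta,\qquad w=\nabla^\perp\Delta^{-1}\theta ,
\end{equation}
and the next, smaller perturbation sees $L+\nabla w$ in place of $L$. Suppose that $L$ stretches the fluid by about $e^{D/2}$ and undoes the stretching, several times in a row. At each turning time an exponentially weak wave produces a large shear in Lagrangian coordinates. Such shears arrange a weak vorticity pattern so that the Riesz transform in \eqref{model} amplifies it by $D^3$. Many amplified patterns are then used to build the same structure, with a larger $D$, in a shorter time interval. The price in $B^1_{\infty,1}$ is $O(D^{-1/2})$, which is summable as $D$ grows geometrically.

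Several ingredients are borrowed. Placing small perturbations where the Lagrangian deformation is large goes back to Bourgain and Li \cite{BL}. Cascades of nested layers were used to produce singularities by C\'ordoba, Mart\'{\i}nez-Zoroa and Zheng \cite{CMZ}. We also use Kelvin waves \cite{CC}, Orr's transient growth \cite{Orr}, and Maurey's sampling argument \cite{Pi}.

Section \ref{s2} contains preliminary estimates. Theorems \ref{Th1} and \ref{Th2} are proved in Sections \ref{s3} and \ref{s4}.

\vskip .1in
\textbf{Notation}: We write $v^\perp=(-v_2,v_1)$, and $\angle(v,v')$ for the angle between the lines spanned by $v$ and $v'$. We write $f\approx g$ if $f/g$ lies between two positive constants. Put $H=\mathrm{diag}(-1,1)$ and
$$\cV_\alpha=\{|v_1|\le\alpha|v_2|\},\quad \cH_\alpha=\{|v_2|\le\alpha|v_1|\},\quad \cV=\cV_{1/50},\quad\cH=\cH_{1/50}.$$
For a trace-free matrix $L$ let $s(L)=L_{22}$ and $\Omega(L)=L_{21}-L_{12}$.

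\section{Preliminaries}\label{s2}

Throughout, $T\le1$, $L(t)$ is a trace-free matrix on $[0,T]$, and
\begin{equation}\label{B}
|B(t)-(1,1)|<1/100 .
\end{equation}
Let $\dot F=LF$, $F(0)=I$. A \emph{material vector} is a nonzero solution of $\dot v=Lv$. The determinant of two material vectors is constant. Define
$$\Sigma(v)x=-\frac{v^\perp\cdot x}{|v|^2}\,v,\qquad m(v)=\frac{(B(t)\cdot v^\perp)^2}{|v|^2}.$$
Thus $\Sigma(v)$ is the shear along $v$ with vorticity one.

\subsection{Several properties of the multipliers}
In the variable $z=F(t)^{-1}x$, equation \eqref{model} becomes
\begin{equation}\label{frame}
\partial_t\theta+\bv[\theta]\cdot\nabla\theta+\cM_t\theta=0,\qquad \bv[\theta]=\nabla^\perp\Big(\tfrac1{2\pi}\log|F(t)\,\cdot|\Big)*\theta ,
\end{equation}
and $\nabla_xw=\cR_t\theta$. Here $\cM_t$ and $\cR_t$ have symbols $m(F\xi^\perp)$ and $\Sigma(F\xi^\perp)$. They are double Riesz transforms in $x$, so they are bounded on $L^q$, $1<q<\infty$, uniformly in $F$. For an interval $I$ put $\cU_I=\exp(-\int_I\cM_t\,dt)$.

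Given linear coordinates $(y,y')$, let $P_j$, $j\in\mathbb Z$, be the Littlewood--Paley projections in $y$ alone, and let $\|f\|_{*}=\sum_j\|P_jf\|_{L^\infty}$.

\begin{lemma}\label{mult}
Uniformly in $F$ and in the coordinates,
\begin{equation}\label{star}
\|\cR_tf\|_*\le C\|f\|_*,\qquad \|(\cU_I-1)f\|_*\le C|I|\,\|f\|_* .
\end{equation}
In orthonormal coordinates, if $\|f\|_{H^3}\le e^N$ with $N\geq1$, then
\begin{equation}\label{log}
\|f\|_{L^\infty}\le\|f\|_*\le CN\|f\|_{L^\infty}+Ce^{-N}.
\end{equation}
\end{lemma}
\begin{proof}
After a linear change of variables, the symbols to be considered on the spectrum of $P_jf$ are $\varphi(k_1)k_ik_l/|k|^2$, with a fixed $\varphi\in C_c^\infty(\R\setminus0)$. For $i=1$ the inverse Fourier transform in $k_2$ is $\frac12\varphi(k_1)|k_1|e^{-|k_1||x_2|}$, possibly multiplied by $\sqrt{-1}\,\mathrm{sgn}(k_1x_2)$. Hence the kernel is integrable. Also $k_2^2/|k|^2=1-k_1^2/|k|^2$. So $\cR_t$ and $\cM_t$ act on that spectrum by convolution with measures of bounded mass. Expanding the exponential gives \eqref{star}. For \eqref{log}, use $\|P_jf\|_{L^\infty}\le C2^{-|j|/2}\|f\|_{H^3}$ when $|j|\geq10N$.
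\end{proof}

The next estimate loses only a small power of $\|F\|$ when $p$ is close to one.

\begin{lemma}\label{flux}
Let $\|F\|\le\cZ$, $\ell\geq1$ and $1<p\le3/2$. If $\mathsf R$ is a $1\times\ell$ rectangle and $n$ is a unit normal to a side of length $\ell$, then
$$\|\bv[f]\cdot n\|_{L^p(\mathsf R)}\le C\log(2\cZ\ell)\,(\cZ^2\ell)^{3(p-1)}\|f\|_{L^p}.$$
\end{lemma}
\begin{proof}
The kernel is the derivative of $\frac1{2\pi}\log|F(z-z_0)|$ along that side. On a line at distance $d$ from $z_0$, the function $|F(z-z_0)|$ is convex, $\cZ$-Lipschitz and at least $d/\cZ$. Its logarithm therefore has variation at most $2\log(1+\cZ^2\ell/d)$ on a segment of length $\ell$. Integrating in $d$ bounds the $L^1\to L^1(\mathsf R)$ norm by $C\log(2\cZ\ell)$. The kernel is also at most $\cZ^2/|z-z_0|$. By the Hardy--Littlewood--Sobolev and H\"older inequalities, the $L^{3/2}\to L^{3/2}(\mathsf R)$ norm is at most $C\cZ^2\ell^{1/2}$. Now interpolate.
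\end{proof}

\subsection{Material vectors}
For $0<\epsilon\le1/50$ let $\cC_\epsilon$ be the convex cone of trace-free matrices with
\begin{equation}\label{cone}
|L_{12}-\epsilon^2L_{21}|\le2\epsilon s(L),\qquad |L_{21}-\epsilon^2L_{12}|\le2\epsilon s(L).
\end{equation}
If $L$ violates these inequalities by at most $\beta s(L)$, and $\epsilon+\beta\le1/50$, then $L\in\cC_{\epsilon+\beta}$.

\begin{lemma}\label{hyp}
On $[t',t]$ let $L=\tilde L+E$, where $\tilde L\in\cC_\epsilon$, $\epsilon\le1/100$ and $\|E\|_{L^1}$ is small. Put $\sigma=\int_{t'}^ts(\tilde L)$. If $v(t')\in\cV_\alpha$ with $\alpha\le4$, then
$$v(t)\in\cV_{\alpha'},\quad \alpha'=\epsilon+C\|E\|_{L^1}+(\alpha-\epsilon)_+e^{-\sigma},\qquad
ce^{\sigma/2}\le\frac{|v(t)|}{|v(t')|}\le Ce^{1.1\sigma}.$$
The angle between two such vectors is multiplied by at most $Ce^{-\sigma}$. The same holds backward in time with $\cH_\alpha$ in place of $\cV_\alpha$.
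\end{lemma}
\begin{proof}
The slope $p=v_1/v_2$ satisfies
\begin{equation}\label{slope}
\dot p=-2s(L)p+L_{12}-L_{21}p^2,\qquad \tfrac{d}{dt}\log|v_2|=s(L)+L_{21}p .
\end{equation}
By \eqref{cone}, $|\tilde L_{21}|\le0.021s(\tilde L)$, and $\frac d{dt}|p|\le-s(\tilde L)(|p|-\epsilon)+C|E|$ for $\epsilon\le|p|\le5$. This gives the first two claims. The third follows from the constancy of the determinant.
\end{proof}

\begin{lemma}\label{angle}
Let $v,v'$ be material vectors for $L,L'$ on an interval with endpoint $t_0$, and put
$$\varpi(t)=|v(t)|^{-2}\Big(|v(t_0)|^2\angle(v,v')(t_0)+\Big|\int_{t_0}^t|v^\perp\cdot(L'-L)v|\,dt'\Big|\Big).$$
If $(1+\|L\|_{L^1})\sup\varpi+\|L'-L\|_{L^1}$ is small, then $\angle(v,v')\le3\varpi$, and $|v'|/|v|$ varies by at most a factor $2$.
\end{lemma}
\begin{proof}
Write $v'=\gamma(v+qv^\perp)$ and $e=|L||q|+|L'-L|$. While $|q|\le1$ we have $\dot\gamma=O(e)\gamma$ and $\frac d{dt}(|v|^2q)=v^\perp\cdot(L'-L)v+O(e)|v|^2q$. Apply Gronwall's inequality and a continuity argument.
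\end{proof}

\begin{lemma}\label{pair}
Let $\epsilon\le1/50$, and let $\mathbf a\in\cH_\epsilon$, $\mathbf b\in\cV_\epsilon$ be unit vectors with $\mathbf a_1,\mathbf b_2>0$. For $\varrho>0$ put $v_\pm=\mathbf a\mp\varrho\mathbf b$. Then $\Sigma(v_+)-\Sigma(v_-)\in\cC_\epsilon$, and
$$s\big(\Sigma(v_+)-\Sigma(v_-)\big)=(1+O(\epsilon))\frac{2\varrho}{1+\varrho^2},\qquad m(v_+)-m(v_-)\approx\frac{\varrho}{1+\varrho^2}.$$
\end{lemma}
\begin{proof}
Write $\mathbf a=e^{i\alpha}$ and $\mathbf b=ie^{i\beta}$. The matrix $P=\Sigma(v_+)-\Sigma(v_-)$ is symmetric, and
$$P_{22}-iP_{12}=\frac i2\Big(\frac{v_+}{\bar v_+}-\frac{v_-}{\bar v_-}\Big)=\frac{2\varrho\cos(\alpha-\beta)}{e^{-2i\alpha}+\varrho^2e^{-2i\beta}} .$$
The argument of this number lies between $2\alpha$ and $2\beta$. Hence $|P_{12}|\le2\epsilon P_{22}/(1-\epsilon^2)$, which is \eqref{cone}. Next, $a'=B\cdot\mathbf a^\perp$ and $b'=-B\cdot\mathbf b^\perp$ lie in $[0.9,1.1]$, and $c'=-\mathbf a\cdot\mathbf b$ satisfies $|c'|\le0.1$. The last claim follows from
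$$m(v_+)-m(v_-)=\frac{4\varrho\,[a'b'(1+\varrho^2)-c'(a'^2+\varrho^2b'^2)]}{(1+\varrho^2)^2-4\varrho^2c'^2}.\qedhere$$
\end{proof}

\subsection{Besov spaces and small-scale perturbations}
We use $\|f\|_{B^s_{\infty,1}}=\sum_{j\geq-1}2^{js}\|\Delta_jf\|_{L^\infty}$ and its homogeneous version; see \cite{BCD}.

\begin{lemma}\label{besov}
For a smooth solution of \eqref{MHD} on $[0,T]$, the norms $\|u\|_{L^\infty B^1_{\infty,1}}$ and $\|b\|_{L^1B^2_{\infty,1}}$ are bounded in terms of $\|\nabla u\|_{L^1L^\infty}$, $\|(u,b)\|_{L^\infty L^\infty}$ and $\|(u_0,b_0)\|_{B^1_{\infty,1}}$.
\end{lemma}
\begin{proof}
Maximal regularity for the heat equation and the product estimate give $\|b\|_{L^1_tB^2_{\infty,1}}\le C+C\int_0^t\|(u,b)\|_{B^1_{\infty,1}}$. The contribution of $b$ on the right is absorbed by interpolation. Since $b\cdot\nabla j=\nabla^\perp\cdot\mathrm{div}(b\otimes b)$, the transport estimate in $B^0_{\infty,1}$ \cite[Chapter 3]{BCD} gives $\|u(t)\|_{B^1_{\infty,1}}\le C+C\|b\|_{L^1_tB^2_{\infty,1}}$. Apply Gronwall's inequality.
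\end{proof}

A \emph{flow} is a solution of \eqref{MHD} in $\bigcap_sC([0,T];H^s)$, together with a particle path $X(t)$. We attach to it $L(t)=\nabla u(X(t),t)$ and $B(t)=b(X(t),t)$.

\begin{lemma}\label{insert}
Given a flow, let $w\in\bigcap_sC([0,T];H^s)$ solve \eqref{model} with a Schwartz initial stream function $\psi_0$, and let $Y(t)$ be a trajectory of $Lx+w$. For every $\varsigma>0$ there is a flow $(u',b',X')$ on $[0,T]$ with $b_0'=b_0$ such that $u_0'-u_0$ is supported within distance $\varsigma$ of $X(0)$, and, for all $t\le T$,
\begin{gather}
\|u_0'-u_0\|_{B^1_{\infty,1}}\le C\|\theta(0)\|_{\dot B^0_{\infty,1}}+\varsigma,\nonumber\\
\|(u'-u,b'-b)\|_{H^1\cap L^\infty}+|X'-X|+|B'-B|+|L'-L-\nabla w(Y)|\le\varsigma,\label{close}\\
\|\nabla u'\|_{L^\infty}\le\max\{\|\nabla u\|_{L^\infty},\,|L|+\|\nabla w\|_{L^\infty}\}+\varsigma .\label{lip}
\end{gather}
\end{lemma}
\begin{proof}
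Let $y=(x-X(t))/r$. Write $u'=u+rw^r(y,t)$ and $b'=b+r\beta^r(y,t)$, with $\beta^r(0)=0$ and $w^r(0)=\nabla^\perp(\chi(\sqrt r\,y)\psi_0)$ for a cutoff $\chi$. The claims about $u_0'$ hold for small $r$. With $U=r^{-1}(u(X+ry)-u(X))$ and $V=r^{-1}b(X+ry)$,
\begin{align*}
\partial_tw^r+(U+w^r)\cdot\nabla w^r+w^r\cdot\nabla U+\nabla q&=(V+\beta^r)\cdot\nabla\beta^r+\beta^r\cdot\nabla V,\\
\partial_t\beta^r+(U+w^r)\cdot\nabla\beta^r+w^r\cdot\nabla V-r^{-2}\Delta\beta^r&=(V+\beta^r)\cdot\nabla w^r+\beta^r\cdot\nabla U .
\end{align*}
All derivatives of $U,V$ of positive order are bounded uniformly in $r$. The usual $H^s$ estimates therefore give a lifespan that depends only on the $H^3$ norm. On any interval where this norm stays bounded, they bound $(w^r,\beta^r)$ in $L^\infty H^s$ and $r^{-1}\nabla\beta^r$ in $L^2H^s$.

Let $r\to0$ on such an interval. Then $\beta^r\rightharpoonup0$, and a subsequence of $w^r$ converges in $C_tL^2_{loc}$ to some $\tilde w$. Multiplying the second equation by $r$ gives $r^{-1}\nabla\beta^r\rightharpoonup-\nabla\Delta^{-1}(B\cdot\nabla)\tilde w$. Hence $\tilde w$ solves \eqref{model}, and $\tilde w=w$ by uniqueness.

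Now subtract the energy identity of $w$ from that of $(w^r,\beta^r)$. The dissipation is weakly lower semicontinuous. The other terms are quadratic forms whose coefficients $\nabla U,\nabla V$ are bounded and converge locally uniformly. Thus $d=\|w^r-w\|_{L^2}^2+\|\beta^r\|^2_{L^2}$ satisfies $d(t)\le o(1)+C\int_0^td$. By interpolation, $(w^r,\beta^r)\to(w,0)$ in $C_tH^3$. Finitely many continuations extend this convergence to $[0,T]$.

Let $X'$ start at $X(0)+rY(0)$. Then \eqref{close} follows. So does \eqref{lip}, because $\nabla w$ vanishes at infinity uniformly in time.
\end{proof}

We call an application of Lemma \ref{insert} a \emph{step}, and $\|u_0'-u_0\|_{B^1_{\infty,1}}$ its \emph{cost}. The errors $\varsigma$ can be chosen as small as we please at each step, so we omit them from the estimates. In particular \eqref{B} is preserved.

\begin{lemma}\label{wave}
Let $v$ be a material vector and $a\in\R$. There is a step with cost and $\|\nabla w\|_{L^\infty}$ at most $C|a|$ which adds $a\exp(-\int_0^tm(v))\Sigma(v)$ to $L$, up to an arbitrarily small uniform error.
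\end{lemma}
\begin{proof}
The Kelvin wave $\theta=a\exp(-\int_0^tm(v))\cos(v(t)^\perp\cdot x)$ solves \eqref{model} exactly. Multiply its stream function by $\chi(\nu F^{-1}x)$, where $\chi$ is even, $\chi(0)=1$ and $\hat\chi\in C_c^\infty$. Modulo gradients, the residual in the velocity equation has size $O(\nu)$ and a Schwartz envelope of width $1/\nu$. So it is $O(\nu^{1/2})$ in $W^{3,4}$. The approximate velocity is bounded in $W^{4,\infty}$. By the standard $W^{3,4}$ estimate, the exact solution with the same data exists on $[0,T]$ and stays within $O(\nu^{1/2})$ of it. Take $Y=0$ and $\nu$ small.
\end{proof}

\section{The proof of Theorem \ref{Th1}}\label{s3}

\subsection{Turning a hyperbolic flow}
We start with a control problem that contains no large parameter.

\begin{lemma}\label{turn}
Let $\epsilon_1>0$. There are $\Lambda,N_*\geq1$ and finitely supported probability measures $\pi_N$ on pairs of directions, piecewise continuous in $N\in[0,N_*]$, with the following property. On $[-\Lambda,\Lambda]$ solve
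\begin{equation}\label{control}
\partial_NL_N=\int[\Sigma(v_+)-\Sigma(v_-)]\,d\pi_N,\qquad L_0=H,
\end{equation}
where $v_\pm$ are the material vectors of $L_N$ with the given directions at $t=-\Lambda$. Then:

{\rm(i)} Outside a set of $N$ of measure at most $\epsilon_1$, we have $v_\pm(-\Lambda)\in\cH_{1/10}$, $v_\pm(\Lambda)\in\cV_{1/10}$, and $\angle(v_+,v_-)\le\epsilon_1/N_*$ at both endpoints.

{\rm(ii)} Every material vector of $L_{N_*}$ that starts in $\cV_{1/10}$ ends in $\cV_{1/10}$, with the sign of its second component reversed.
\end{lemma}
\begin{proof}
The directions may be prescribed at any convenient time and then transported to $-\Lambda$. Let $a\le\epsilon_1/2$ be small and $d=1/a$. Let $\varphi$ be even, equal to $-1$ for $|t|\le d-1$ and to $1$ for $|t|\geq d+1$, with smooth monotone transitions of a fixed shape.

\emph{Step 1: approaching $\varphi H$.} If $L=\dot\sigma H$ and $\sigma(0)=0$, the pair $v_\pm=(e^{\lambda-\sigma},\mp e^{\sigma-\lambda})$ contributes $\mathrm{sech}(2(\sigma-\lambda))H$. Exchanging $v_\pm$ changes the sign. After reparametrizing $N$, we can thus realize
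$$\partial_N\dot\sigma=f_N(\sigma),\qquad\sigma(0)=0,$$
whenever $f_N$ is a finite combination of translates of $\mathrm{sech}(2\,\cdot)$. These combinations are dense in $C_0(\R)$, because the Fourier transform of $\mathrm{sech}$ has no zeros.

Allow for the moment any $f_N\in C_c^\infty$. Start from $\dot\sigma=\varphi$. For $0\le N\le2$ use a cutoff $0\le f\le1$ equal to $1$ on $[-10d,10d]$. This produces $\sigma^*$ with $\dot\sigma^*\geq1$ everywhere and $\dot\sigma^*=1$ for large $|t|$. The path $\sigma_N=(1-N)t+N\sigma^*$, $0\le N\le1$, is realized by $f_N=(\dot\sigma^*-1)\circ\sigma_N^{-1}$. Following this path, and then the first one backward, leads from $H$ to $\varphi H$.

Approximate these $f_N$ uniformly by realizable controls. Gronwall's inequality controls the error on a large fixed time interval. Outside it, $\sigma$ stays beyond the supports of the $f_N$, so $\dot\sigma$ stays close to $1$. We thus reach a diagonal $L$ with $|L-\varphi H|\le a^3$ on $\R$. All pairs used so far satisfy (i) when $\Lambda\geq2d$ is large.

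\emph{Step 2: two small perturbations.} For a duration $a$ in $N$, use the pair $(1,1),(2,1)$ prescribed at $t=-d$. Then do the same at $t=d$. Now $L=\varphi H+O(a)$. Let $p$ be the slope at $-d$ of a vector starting in $\cV_{1/10}$. Let $p^*$ be the slope at $-d$ of the material vector that is vertical at $t=0$. By \eqref{slope},
$$p-p^*=\int_{-\Lambda}^0\exp\Big(2\int_{-d}^t\varphi\Big)L_{12}(t)\,dt+O(a^2).$$
As $a\to0$, the two vectors of the second pair become parallel near $-d$. Hence, locally uniformly in $t+d$, $L_{12}/a$ tends to the contribution of the first pair under the diagonal flow. That contribution has a strict sign, so $|p-p^*|\geq ca$.

Since $d=1/a$, the vector reaches $t=0$ in $\cH_{1/10}$, on the side determined by the sign of $p-p^*$. The same computation at $t=d$, with the axes exchanged, shows that it ends in $\cV_{1/10}$. Exchanging the members of the second pair reverses the side on which it ends. One of the two choices gives (ii).
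\end{proof}

\subsection{Configurations}
Constants are fixed in the following order. First comes a small absolute $\epsilon_1$, which determines $\Lambda$ and $N_*$. Then come a small $\delta$, a small $\epsilon$ and a large $\Gamma$, where $1/\delta$ and $\Gamma$ are odd integers. Finally $D$ is large. Put
$$M=23,\quad K=\delta D,\quad S=D^{3/2},\quad h=D/S,$$
$$\eta=e^{-D/2},\quad A=e^{-D^{1/2}},\quad Q=e^{D^{1/3}} .$$
Constants never depend on $D$. \emph{In an expression $e^{\pm CK}$ or $e^{O(K)}$ the constant is absolute.} Thus $CK\le D/100$ by the choice of $\delta$. Other constants may depend on $\delta,\epsilon,\Gamma$ unless they are called absolute.

Given $\tau_0$, define for $1\le k\le M$
$$\tau_k=\tau_0+kh,\quad t_k=\tau_k-h/2,\quad G_k=\{|t-t_k|\le\Lambda/S\},\quad I_k=\{|t-t_k|\le h/4\},$$
and let $T=\tau_M+K/S$, $W=[\tau_M,T]$. We call the $G_k$ \emph{gaps}. The \emph{defect} $\mu_k$ is the angle, at the right end of $G_k$, between the material vector that is vertical at $\tau_{k-1}$ and the one that is horizontal at $\tau_k$. A small defect means that what is stretched before the gap is contracted after it.

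\begin{define}
A flow on $[0,T]$ satisfying \eqref{B} is a \emph{$D$-configuration} if:
\begin{itemize}
\item[(C1)] $\int_0^{\tau_0}|L|+\int_{\tau_0}^{\tau_M}|L-SH|\le K/2$.
\item[(C2)] On $[\tau_0,T]$ we have $L=\tilde L+E$ with $\|E\|_{L^2}\le1-1/D$. In the gaps, $|\tilde L|\le(2N_*+4)S$. Outside them, $\tilde L\in\cC_{1/100}$ and $S/2\le s(\tilde L)\le3S$. On $W$, $\tilde L\in\cC_{\epsilon-D^{-1/8}}$.
\item[(C3)] $\mu_k\le e^{-D^{1/5}}$ for $1\le k\le M$.
\end{itemize}
\end{define}

Fix a $D$-configuration with matrix $L^\circ$. Until the next configuration is built, all our flows satisfy
\begin{equation}\label{near}
\|L-L^\circ\|_{L^2(0,\tau_M)}\le e^{-D^{1/6}} .
\end{equation}
Hence Lemma \ref{hyp} applies on $[\tau_0,\tau_M]$ outside the gaps. Together with Lemma \ref{angle} it gives, for two such flows,
\begin{equation}\label{defect}
|\mu_k'-\mu_k|\le C\int_{\tau_{k-1}}^{\tau_k}e^{-S|t-t_k|/2}|L'-L|\,dt .
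\end{equation}
Let $\Phi_k=F(\tau_k)F(\tau_{k-1})^{-1}$. A flow is \emph{tuned} if $e^{4K}\le\|\Phi_k\|\le e^{5K}$ for all $k$. Let $v_k$ be the material vector that is horizontal at the left end of $G_k$, normalized so that $e_k=v_k(0)$ is a unit vector.

\begin{lemma}\label{tune}
A flow with defects at most $\mu\le e^{-D^{1/5}}$ can be tuned by $M$ Kelvin waves of total amplitude at most $D^C(\mu+e^{-D+7K})$. A tuned flow satisfies $\mu_k\le e^{-D+CK}$, $\|F(\tau_k)\|\le e^{CK}$, and the following.
\begin{itemize}
\item[(T1)] $v_k(\tau_l)\in\cV$ for $l\geq k$, and $|\det(e_k,e_l)|\geq e^{-CK}$ for $l\ne k$.
\item[(T2)] $|v_k(t)|=e^{-D/2+S|t-t_k|+O(K)}$ on $[\tau_{k-1},\tau_k]$, and $|v_k|\geq e^{-CK}$ on the rest of $[0,\tau_M]$.
\item[(T3)] Between $I_k$ and $I_{k+1}$ we have $v_k\in\cV$ and $v_{k+1}\in\cH$. There $|v_k|/|v_{k+1}|$ passes from below $e^{-D/4}$ to above $e^{D/4}$.
\end{itemize}
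\end{lemma}
\begin{proof}
Before $G_k$, take as a basis the normalized values of $v_k$ and of the material vector vertical at $\tau_{k-1}$. After $G_k$, use the one horizontal at $\tau_k$ and the one vertical at the right end of $G_k$. The first vector of each basis lies in $\cH_{1/90}$ and the second in $\cV_{1/90}$. By (C1) and \eqref{slope}, their logarithmic growth over $[t',t]$ differs from $\mp S(t-t')$ by at most $K$. In these bases
$$\Phi_k=\begin{pmatrix}e^{-d_2}&0\\0&e^{d_2}\end{pmatrix}\Xi\begin{pmatrix}e^{-d_1}&0\\0&e^{d_1}\end{pmatrix},\qquad |d_i-D/2|\le K,$$
with $\|\Xi^{\pm1}\|\le C$ and $|\Xi_{22}|\approx\mu_k$. Hence $|\Xi_{12}|,|\Xi_{21}|\geq c$. All entries of $\Phi_k$ except the $(2,2)$ entry are $O(e^{2K})$.

Suppose $e^{4K}\le\|\Phi_k\|\le e^{5K}$. Then the $(2,2)$ entry dominates. So $\mu_k\le e^{-D+CK}$, $\Phi_k\cV\subset\cV$ and $\Phi_k^{-1}\cH\subset\cH$. Moreover,
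\begin{equation}\label{back}
v(\tau_k)\in\cH\quad\Longrightarrow\quad |v|\geq c|v(\tau_k)|\ \text{ on }[\tau_{k-1},\tau_k].
\end{equation}
Indeed, let $|v(\tau_k)|=1$. At the left end of $G_k$ the components of $v$ have sizes comparable to $\mu_ke^{d_2}$ and $e^{d_2}$. Their product is at least $1$, and it is conserved up to a bounded factor before the gap.

We tune $\Phi_1,\dots,\Phi_M$ in this order. A wave of amplitude $a$ along $v_k$ leaves $v_k$ unchanged. Direct differentiation shows that it replaces $\Phi_l$ by
$$\big(I+a\beta_l\Sigma(v_k(\tau_l))\big)\Phi_l,\qquad \beta_l=\int_{\tau_{l-1}}^{\tau_l}e^{-\int_0^tm(v_k)}\frac{|v_k(\tau_l)|^2}{|v_k(t)|^2}\,dt .$$
For $l=k$ this adds to the second column of $\Xi$ a multiple of the first. The multiple is linear in $a$ and has size at least $c|a|/S$. So we can make the $(2,2)$ entry of $\Phi_k$ equal to $e^{9K/2}$, with $|a|\le CS(\mu_k+e^{-D+7K})$. For $l<k$, \eqref{back} gives $\beta_l\le C$, and $\Phi_l$ stays tuned. By \eqref{defect}, later defects change by at most $C|a|$. This proves the first assertion.

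For $k<l$ we have $v_k(\tau_{l-1})\in\cV$ and $v_l(\tau_{l-1})\in\cH$. Since $\|F(\tau_{l-1})\|\le e^{CK}$, (T1) follows. The first part of (T2), and (T3), follow from the growth rates above and $|\Xi_{21}|\geq c$. On $[\tau_{l-1},\tau_l]$ with $l\neq k$, use $|v_k||v_l|\geq|\det(e_k,e_l)|$. On $[0,\tau_0]$, use (C1).
\end{proof}

\subsection{Amplification}
A material vector is \emph{$Q$-expanding} on an interval if $|v(t)|\geq Q^{-1}|v(t')|$ whenever $t'\le t$. In this subsection we assume:
\begin{equation}\label{adm}
\int_W|L|\le\Gamma^2D,\quad\text{and every $v$ with $v(\tau_M)\in\cV$ is $Q$-expanding on $W$.}
\end{equation}
Two material vectors $v_\pm$ form an \emph{admissible pair} if:
\begin{itemize}
\item[(P1)] at time $\tau_M$ they lie in $\cH$ and make an angle at most $A$;
\item[(P2)] for some $t_*\in W$ they are $Q$-expanding on $[t_*,T]$, and $Q$-expanding backward in time on $[\tau_M,t_*]$;
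\item[(P3)] $|v_\pm|\geq e^{-10K}|v_\pm(\tau_M)|$ on $W$.
\end{itemize}
The \emph{field} of the pair is zero before $\tau_M$, and on $W$ it is
\begin{equation}\label{Pi}
\Pi=U_+\Sigma(v_+)-U_-\Sigma(v_-),\qquad U_\pm(t)=\exp\Big(-\int_{\tau_M}^tm(v_\pm)\Big).
\end{equation}
Kelvin waves would add $A\Pi$ to $L$ at a cost of order $A$. The following proposition, which is the key to the proof, lowers this cost by a factor $D^3$.

\begin{prop}\label{amp}
Assume \eqref{adm} and $\mu_k\le\eta e^{-K/2}$ for all $k$. Let $\bar\Pi$ be an average of fields of admissible pairs. Then finitely many steps, of total cost at most $CAD^{-3}$, lead to a flow with the same bound on the defects and with
$$\|L'-L-A\bar\Pi\|_{L^2(0,T)}\le A^{3/2}.$$
Each step has $\|\nabla w\|_{L^\infty}\le1$. The $L^2(0,\tau_0)$ norms of the successive changes of $L$ sum to at most $A^{3/2}$.
\end{prop}

We prepare the proof with two lemmas about a tuned flow satisfying \eqref{adm}. A function is \emph{tame} if its $H^s$ norm is at most $e^{C_sK}$ for each $s$, with absolute $C_s$. Only finitely many $s$ are used. Put
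$$y_k=e_k^\perp\cdot z,\qquad \alpha_k(t)=\kappa_k\,e^{-\int_0^tm(v_k)}|v_k(t)|^{-2},$$
where $\kappa_k$ is determined by $\int_{I_k}\alpha_k=1$. By (T1), (T2) and \eqref{adm},
\begin{equation}\label{alpha}
\kappa_k\le e^{-D+CK},\qquad\alpha_k\le e^{CK}\ \text{ on }I_k,\qquad\alpha_k\le e^{-D/2+CK}\ \text{ on }[0,T]\setminus I_k .
\end{equation}
Let $\bar e(t)$ be the direction of the long axis of the ellipse $F(t)\{|z|\le1\}$.

Fix a real $\vartheta_0$ with $0\le\hat\vartheta_0\in C_c^\infty(\R^2\setminus0)$ and $\vartheta_0(0)=1$. Given tame real profiles $g_k\in C_c^\infty(-2,2)$, let $\bv_0=-\alpha_kg_k(y_k)e_k$ on $I_k$, and $\bv_0=0$ at other times. Define $\vartheta$ by $\vartheta(0)=\vartheta_0$ and
$$\partial_t\vartheta+\bv_0\cdot\nabla\vartheta+m(\bar e)\vartheta=0\ \text{ on each }I_k,\qquad \partial_t\vartheta+\cM_t\vartheta=0\ \text{ otherwise}.$$
Across $I_k$, the function $\vartheta$ is replaced by $c_k\vartheta(z+g_k(y_k)e_k)$, where $c_k=1+O(h)$ does not depend on the profiles. So $\vartheta$ is bounded in $L^q$, and is bounded by $e^{CK}$ in $W^{4,q}$, for each fixed $q\in(1,\infty)$. Let $Z$ be the trajectory of $\bv_0$ with $Z(T)=0$, and put
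$$\cY(t)=(\cR_t\vartheta(t))(Z(t)).$$
By Lemma \ref{mult}, $|\cY|\le D^C$.

On $I_k$ we have $\|F\|\geq e^{D/5}$ by (T2). Hence $\angle(F\xi^\perp,\bar e)\le Ce^{-D/5}$ outside a double sector of aperture $e^{-D/5}$. On the sector we use the H\"older and Hausdorff--Young inequalities and the bounds in $W^{1,3/2}$ and $H^2$. This gives
\begin{equation}\label{thin}
\|(\cM_t-m(\bar e))\vartheta\|_{L^2}+\|(\cR_t-\Sigma(\bar e))\vartheta\|_{L^\infty}\le e^{-D/30+CK},\qquad t\in I_k .
\end{equation}

The first lemma shows that the nonlinear equation reproduces this linear evolution.

\begin{lemma}\label{real}
For $\gamma\in[-1,1]$ there is a step of cost at most $C\eta$, with $\|\nabla w\|_{L^\infty}\le1$ and
$\|L'-L-\eta\gamma\cY\|_{L^2(0,T)}\le\eta e^{-K}$.
\end{lemma}
\begin{proof}
Let $\cZ=e^{2\Gamma^2D}\geq\sup\|F\|$ and $\ell=\cZ^2e^D$. Choose $p>1$, depending only on $\delta$ and $\Gamma$, so close to $1$ that the constant in Lemma \ref{flux} and $\ell^{2/q}$, $q=p/(p-1)$, are at most $e^K$.

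\emph{Step 1: the waves that produce the shears.} Let $\tilde g_k$ be $g_k$ with the frequencies below $e^{-C_1K}$ smoothly removed. The large constant $C_1$ is fixed at the end. Let $y_k'=e_k\cdot z$, let $\chi$ be real with $\hat\chi\in C_c^\infty$ and $\chi(0)=1$, and put
$$\zeta_k(t)=\cU_{[0,t]}\big[\kappa_k\tilde g_k'(y_k)\chi(y_k'/\ell)\big],\qquad\zeta=\sum_k\zeta_k .$$
Write $\xi=\xi_1e_k^\perp+\xi_2e_k$. On the spectrum of $\zeta_k$ we have $|\xi_2/\xi_1|\le e^{CK}/\ell$. Thus $F\xi^\perp=-\xi_1v_k$ up to a relative error $e^{-D+CK}$, and similarly for its derivatives in $(\xi_1,\ell\xi_2)$. So $\zeta_k/\kappa_k$ has Schwartz seminorms at most $e^{CK}$ in the variables $(y_k,y_k'/\ell)$. Its stream function is
$$\alpha_k(t)\big[(\partial^{-1}\tilde g_k)(y_k)\chi(y_k'/\ell)+O(e^{-D+CK})\big],$$
with the error measured in the same seminorms.

Each term of $\bv[\zeta_k]\cdot\nabla\zeta_k$ contains a $y_k'$ derivative, hence a factor $1/\ell$. For $l\neq k$ we have $|\bv[\zeta_l]\cdot\nabla\zeta_k|\le\kappa_ke^{CK}\langle y_k\rangle^{-2}\langle y_l\rangle^{-2}$. By (T1) and \eqref{alpha},
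\begin{equation}\label{zeta}
\|\bv[\zeta]\cdot\nabla\zeta\|_{L^p}+\|\zeta\|_{L^q}+\|\cR_t\zeta\|_{L^\infty}+\|\zeta(0)\|_{\dot B^0_{\infty,1}}\le e^{-D+CK}.
\end{equation}
Apply Lemma \ref{flux} on $1\times\ell$ rectangles for the term containing $\partial_{y_k}\zeta_k$, and on unit squares otherwise. Summing, we obtain for all $f$ and $g$
\begin{equation}\label{fl}
\begin{aligned}
\|\bv[f]\cdot\nabla\zeta\|_{L^p}&\le e^{-D+CK}\|f\|_{L^p},\\
\|\bv[f]\cdot\nabla g\|_{L^p}&\le Ce^K\|f\|_{L^p}\|g\|_{W^{3,p}}.
\end{aligned}
\end{equation}

\emph{Step 2: the nonlinear solution.} Solve \eqref{frame} with $\theta(0)=\zeta(0)+\eta\gamma\vartheta_0$. The cost is at most $C\eta$. While $\|\nabla w\|_{L^\infty}\le1$, we have $\|\theta\|_{L^q}\le C\eta$ and $\|\nabla_x\theta\|_{L^q}\le C\cZ$. Therefore
$$\|\nabla w\|_{L^\infty}\le C\|\theta\|_{L^q}^{1-2/q}\|\nabla_x\theta\|_{L^q}^{2/q}\le e^{-D/4},$$
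and the solution is smooth on $[0,T]$.

The evolution operator of $\mathcal T=\partial_t+\bv[\theta]\cdot\nabla+\cM_t$ is bounded on $L^p$, $L^2$ and $L^q$. The function $\rho=\theta-\zeta$ solves
$$\mathcal T\rho=-\bv[\rho]\cdot\nabla\zeta-\bv[\zeta]\cdot\nabla\zeta .$$
By \eqref{zeta} and \eqref{fl}, $\|\rho\|_{L^p}\le C\eta$. Write $\rho=\eta\gamma\vartheta^\sharp+\rho'$, where $\mathcal T\vartheta^\sharp=0$ and $\vartheta^\sharp(0)=\vartheta_0$. Then $\|\rho'\|_{L^p}\le e^{-D+CK}$. Since $\mathcal T(\zeta+\rho')=0$, the same bound holds in $L^q$. It therefore holds in $L^2$.

\emph{Step 3: comparison with $\vartheta$.} Call a quantity \emph{negligible} if, for any prescribed absolute $C_2$, it is at most $e^{-C_2K}$ once $C_1$ is large. We have
$$\mathcal T\vartheta=\bv[\rho]\cdot\nabla\vartheta+(\bv[\zeta]-\bv_0)\cdot\nabla\vartheta+\mathbf 1_{\cup I_k}(\cM_t-m(\bar e))\vartheta .$$
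The first term is at most $\eta e^{CK}$ in $L^p$. The third is negligible in $L^2$ by \eqref{thin}. By Step 1, $|\bv[\zeta]-\bv_0|$ is at most a negligible constant plus $e^{CK}|z|/\ell$. Also $\||z|\nabla\vartheta\|_{L^2}\le\cZ^2e^{CK}$, because $|\xi||\nabla_\xi m(F\xi^\perp)|\le C\cZ^2$. So the second term is negligible in $L^2$.

Hence $f=\vartheta^\sharp-\vartheta$ splits as $f_1+f_2$ with $\|f_1\|_{L^p}$ and $\|f_2\|_{L^2}$ negligible. It is bounded in $L^q$, and $\|f\|_{L^2}^2\le\|f\|_{L^q}\|f_1\|_{L^p}+\|f\|_{L^2}\|f_2\|_{L^2}$. So $f$ is negligible in $L^2$. We conclude that $\eta^{-1}\cR_t\theta-\gamma\cR_t\vartheta$ is negligible in $L^2+L^\infty$, uniformly in time.

\emph{Step 4: choice of the particle.} Let $\varphi(0)$ be a tame probability density supported near $Z(0)$. Let $\varphi$ and $\varphi^\sharp$ be its transports by $\bv_0$ and $\bv[\theta]$. Choose the support, independently of $C_1$, so small that $|\cR_t\vartheta-\cY|\le e^{-2K}$ on the support of $\varphi(t)$. The argument of Step 3 shows that $\varphi^\sharp-\varphi$ is negligible in $L^2$. Both densities have mass one, and $|\cR_t\vartheta-\cY|^2-|\cY|^2$ is at most $e^{CK}$ in $L^2$. Therefore, for large $C_1$,
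$$\int_0^T\!\!\int\varphi^\sharp\,|\eta^{-1}\cR_t\theta-\gamma\cY|^2\,dz\,dt\le e^{-3K}.$$
Along some trajectory of $\bv[\theta]$, the time integral of the squared error is thus at most $e^{-3K}$. Use this trajectory in Lemma \ref{insert}.
\end{proof}

The second lemma is where the magnetic field produces the gain. Let $t_\circ$ be the right end of $I_M$.

\begin{lemma}\label{gain}
Given an admissible pair, there are a random $\gamma\in[-1,1]$ and random, uniformly tame profiles $g_k$ such that $\|\gamma\cY\|_{L^2(0,t_\circ)}\le e^{-K}$ always, and
$$|\EE[\gamma\cY]-D^3\Pi|\le D^C\big(e^{-K}+\angle(v_+,v_-)(\tau_M)\big)\quad\text{on }[t_\circ,T].$$
\end{lemma}
\begin{proof}
Let $\cU_0$ be the multiplier of the time interval before $I_1$, and $\cU_k$ that of the interval between $I_k$ and $I_{k+1}$. For tame functions write $f\simeq f'$ if $\|f-f'\|_{L^\infty}\le D^Ce^{-K}$. By Lemma \ref{mult}, the operators $\cU_I$ and $\cR_t$ preserve this relation.

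\emph{Step 1: random shears act as multiplications.} Let $\phi_k\in C_c^\infty(-1,1)$ be tame and complex valued, with $|\phi_k|\le1$. Let $R=e^{CK}$ be large. Choose $\gamma_k\in\{\pm1,\pm i\}$, $\nu\in[0,1]$ and $r\in[R,2R]$ uniformly and independently, and put
$$g_k(y)=r\,\chi_1\big(R(\nu-\mathrm{Re}(\bar\gamma_k\phi_k(y)))\big)\chi_2(y).$$
Here $\chi_1$ is a smooth step equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and $\chi_2\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$.

Let $|y|\le1$. Outside an event of probability at most $1/R$, we have $g_k(y)=0$ if $\nu\le\mathrm{Re}(\bar\gamma_k\phi_k(y))$, and $g_k(y)=r$ otherwise. For $|y|>1$, $g_k(y)$ is independent of $\gamma_k$. The Cauchy--Schwarz inequality in $r$ and the trace theorem give
$$\EE\big[\gamma_kf(z+g_k(y_k)e_k)\big]=\tfrac14\phi_k(y_k)f(z)+O(R^{-1/2}\|f\|_{H^2}).$$
Make independent choices for different $k$. Then
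\begin{equation}\label{mean}
\EE[\gamma_1\cdots\gamma_M\vartheta(t_\circ)]\simeq4^{-M}c_1\cdots c_M\,\Theta,\qquad
\Theta=\phi_M\,\cU_{M-1}\phi_{M-1}\cdots\cU_1\phi_1\,\cU_0\vartheta_0,
\end{equation}
where $\phi_k$ stands for multiplication by $\phi_k(y_k)$.

\emph{Step 2: three multiplications gain $D^{1/2}$.} Let $f$ be tame, with $|f(0)|\geq c$ and $\|f\|_{L^\infty}\le C|f(0)|$. We choose $\phi_k,\phi_{k+1},\phi_{k+2}$ so that $f_3=\cU_{k+2}\phi_{k+2}\,\cU_{k+1}\phi_{k+1}\,\cU_k\phi_kf$ satisfies
\begin{equation}\label{cycle}
|f_3(0)|\geq cD^{1/2}|f(0)|,\qquad\|f_3\|_{L^\infty}\le C|f_3(0)| .
\end{equation}
Let $\psi_0$ be an even cutoff with $\mathbf 1_{[-1,1]}\le\psi_0\le\mathbf 1_{[-2,2]}$, and $\psi(\xi)=\psi_0(e^{-K}\xi)-\psi_0(2\xi)\geq0$. Define $a$ by $\hat a=c\psi(\xi)/(i\xi)$. This is a difference of two mollified sign functions, so $|a(y)|\le\langle y\rangle^{-2}$ for a small absolute $c$. Cutting it off at $|y|=e^K$ does not affect $\simeq$. Let $\phi$ be a fixed bump with $0\le\phi\le\phi(0)=1$. Take
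$$\phi_k=\phi(\cdot/\rho_1),\qquad\phi_{k+1}=a(\cdot/\rho_2),\qquad\phi_{k+2}=a(\cdot/\rho_3),$$
with $\rho_i=e^{-CK}$ chosen successively very small. Then, up to $\simeq$, the function multiplied by $\phi_l(y_l)$ may be replaced by its restriction to the line $y_l=0$. By (T1) this restriction is a tame function of $y_{l+1}$.

Apply \eqref{star} in the variable $y_k$. Up to $\simeq$, the restriction of $\cU_k\phi_kf$ to $y_{k+1}=0$ is a function $p_1$ with
$$\|p_1\|_{\dot B^0_{\infty,1}(\R)}\le C|f(0)|,\qquad p_1(0)=(1+O(h))f(0).$$
Next apply \eqref{star}, in the variable $y_{k+2}$, to $a(y_{k+1}/\rho_2)p_1(y_{k+2})$. After $\cU_{k+1}$, the restriction to $y_{k+2}=0$ is $f(0)[a(y_{k+1}/\rho_2)+O(h)]$. So $\cU_{k+2}$ acts on
$$f(0)\big[a(y_{k+2}/\rho_3)\,a(y_{k+3}/\rho')+O(h)\big],\qquad|\rho'|=e^{O(K)},$$
with a tame error. By Lemma \ref{mult}, $\|f_3\|_{L^\infty}\le CKh|f(0)|$, and the error contributes $O(Kh^2)|f(0)|=O(1)|f(0)|$ to $f_3(0)$.

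Let $U(\xi_1,\xi_2)=\exp(-\int m(\xi_1v_{k+2}+\xi_2v_{k+3})\,dt)$ be the symbol of $\cU_{k+2}$. The main term contributes a fixed nonzero multiple of
$$f(0)\int_0^\infty\!\!\int_0^\infty\big[U(\xi_1,\xi_2)-U(\xi_1,-\xi_2)\big]\psi(\rho_3\xi_1)\psi(\rho'\xi_2)\,\frac{d\xi_1d\xi_2}{\xi_1\xi_2}.$$
By (T3) and Lemma \ref{pair}, the bracket has one sign. The ratio $\xi_1|v_{k+2}|/(\xi_2|v_{k+3}|)$ passes through $1$, and by (C2) it stays comparable to $1$ for a time $1/S$. So the bracket has modulus at least $c/S$. The integral therefore has modulus at least $cK^2/S=c\delta Kh=c\delta^2D^{1/2}$. This proves \eqref{cycle}.

Since $\hat\vartheta_0\geq0$, we have $\cU_0\vartheta_0(0)=\|\cU_0\vartheta_0\|_{L^\infty}\geq c$. Seven applications of \eqref{cycle} fix $\phi_1,\dots,\phi_{21}$ and give a tame $f$ with $\|f\|_{L^\infty}\le C|f(0)|$ and $|f(0)|\geq cD^{7/2}$.

\emph{Step 3: producing the pair.} Let $\rho=e^{-CK}$ be small and then $\lambda=e^{CK}$ large. Put
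$$\phi_{22}(y)=\phi(y/\rho)e^{i\lambda y},\qquad\phi_{23}(y)=\tfrac12\phi(y)(e^{i\lambda_+y}-e^{i\lambda_-y}).$$
Choose $\lambda_\pm$ so that $\xi_\pm=\lambda e_{22}^\perp+\lambda_\pm e_{23}^\perp$ is perpendicular to $v_\pm(0)$. By (T1) and (P1), $|\lambda_\pm|\le e^{CK}\lambda$ and $|\xi_\pm|\geq e^{-CK}\lambda$. Then
$$\Theta=\tilde\Theta\,(e^{i\xi_+\cdot z}-e^{i\xi_-\cdot z}),\qquad\tilde\Theta=\tfrac12\phi(y_{23})e^{-i\lambda y_{22}}\,\cU_{22}(\phi_{22}f).$$
The Sobolev norms of $\tilde\Theta$ are bounded independently of $\lambda$. Since $\phi_{22}$ is bounded in $\dot B^0_{\infty,1}(\R)$, \eqref{star} gives $|\tilde\Theta(0)|\geq|f(0)|/4$ as in Step 2.

Frequencies farther than $\sqrt\lambda$ from $\xi_\pm$ contribute $O(e^{-K})$. For the other frequencies, apply Lemma \ref{angle} with $L'=L$, starting from $\tau_M$. By (P3) going forward, and Lemma \ref{hyp} going backward, $\angle(F\xi^\perp,v_\pm)\le e^{CK}\lambda^{-1/2}$ on $[t_\circ,T]$. Hence
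$$(\cR_t\,\cU_{[t_\circ,t]}\Theta)(0)=\tilde\Theta(0)\Big[e^{-\int_{t_\circ}^tm(v_+)}\Sigma(v_+)-e^{-\int_{t_\circ}^tm(v_-)}\Sigma(v_-)\Big]+O(e^{-K}).$$
On $[t_\circ,\tau_M]$ the angle between $v_+$ and $v_-$ is at most $C\angle(v_+,v_-)(\tau_M)$. Up to an error of that size, the bracket is a constant $1+O(h)$ times $\Pi$. By \eqref{mean}, the required mean is obtained with $\gamma=\mathrm{Re}(c_0\gamma_1\cdots\gamma_M)$ for some complex $c_0$ with $|c_0|\le CD^{-1/2}\le1$.

\emph{Step 4: early times.} We use a larger value $R_M=e^{CK}$ of $R$ for the last shear. Since $\phi_M(0)=0$, we have $g_M(0)=r$ with probability at least $1-1/R_M$. In that case $Z=re_M$ at the left end of $I_M$. Before $I_M$, $\cY(t)$ is then the value at $re_M$ of a tame function that does not depend on $g_M$. By \eqref{thin}, on $I_M$ it is bounded by such a value plus $e^{-D/30+CK}$.

Averaging in $r$ gives $\EE\|\cY\|^2_{L^2(0,t_\circ)}\le e^{-4K}$ for large $R_M$. Redefine $\gamma=0$ on the event $\|\cY\|_{L^2(0,t_\circ)}>e^{-K}$. This changes the mean by at most $D^Ce^{-2K}$.
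\end{proof}

\begin{proof}[Proof of Proposition \ref{amp}]
We may assume that the average is finite. We perform $n=\lfloor A/(\eta D^3)\rfloor$ rounds. Inductively, the matrix stays within $CA$ of the original $L$ in $L^2(0,T)$.

In each round, first tune the flow by Lemma \ref{tune}. The amplitude needed is at most $D^C\eta e^{-K/2}$. Replace each pair by the current material vectors with the same values at $t_*$. By Lemma \ref{angle}, their directions and fields change by at most $CAQ^2$. Conditions \eqref{adm}, (P2) and (P3) persist up to bounded factors, and (P1) up to an angle $CAQ^2$. The proofs of the last two lemmas are unaffected by these changes.

Choose a pair at random according to the average, and then apply Lemma \ref{gain}. This gives a random element $\cY_i=\gamma\cY$ of $L^2(0,T)$ with
$$\|\cY_i\|\le D^C,\qquad\|\EE\cY_i-D^3\bar\Pi\|\le D^CAQ^2 .$$
Select an outcome for which $\cY_i-\EE\cY_i$ has nonpositive inner product with the sum of the deviations selected in earlier rounds. Realize it by Lemma \ref{real}. By this selection, the sum of the first $i$ deviations has norm at most $D^C\sqrt i$. After $i\le n$ rounds, the matrix thus differs from $L+i\eta D^3\bar\Pi$ by at most
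$$D^C\big(\eta\sqrt n+n\eta(AQ^2+e^{-K/2})\big)\le\tfrac12A^{3/2}.$$

Each realization changes $L$ by at most $2\eta e^{-K}$ in $L^2(0,t_\circ)$, and by at most $D^C\eta$ afterwards. By \eqref{defect}, the new defects are at most
$$e^{-D+CK}+C\eta e^{-K}+D^C\eta e^{-D/8}\le\eta e^{-K/2}.$$
This closes the induction. Each round costs at most $C\eta$, and the remaining assertions follow by summation.
\end{proof}

\subsection{From one configuration to the next}
Primes now refer to the parameter $D'=\Gamma D$.

\begin{prop}\label{renew}
Finitely many steps, of total cost at most $CD^{-1/2}$, turn a $D$-configuration into a $D'$-configuration with $\tau_0'=\tau_M+K/(2S)$, $T'<T$ and
\begin{equation}\label{Om}
\Omega(\tilde L')\le\Omega(\tilde L^\circ)-cD\quad\text{on }W'.
\end{equation}
Each step has $\|\nabla w\|_{L^\infty}\le1$. The $L^2(0,\tau_0)$ norms of the successive changes of $L$ sum to at most $1/D$.
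\end{prop}
\begin{proof}
First tune the flow, with amplitude at most $D^Ce^{-D^{1/5}}$. We shall then apply Proposition \ref{amp} at most $CD^{5/2}/A$ times. This gives the stated cost, \eqref{near}, and the last two assertions. The tuning waves and the errors in Proposition \ref{amp} total at most $e^{-D^{1/6}}$ in $L^2$. We add them to $E$.

For large $\Gamma$ we have $T'-\tau_0'=(MD'+K')/S'\le K/(4S)$. Divide $[\tau_0',T']$ into \emph{blocks} of length $K/S'$. Their number does not depend on $D$. Each $t_k'$ is the midpoint of a block, because $\Gamma/\delta$ is odd. We treat the blocks from the last to the first. In each block we raise the strain to about $S'$. If its midpoint is some $t_k'$, we then insert a turn.

Split each field \eqref{Pi} into its \emph{principal part} $U_+(\Sigma(v_+)-\Sigma(v_-))$ and its \emph{remainder} $(U_+-U_-)\Sigma(v_-)$. On $W$ write $L=\hat L+P+E$. Initially $\hat L=\tilde L^\circ$ and $P=0$. Principal parts are added to $\hat L$. Remainders, and tails of size $e^{-cK}$, are added to $P$. Let $v^u$ be the material vector equal to $(0,1)$ at $\tau_M$, and put $t_k^\dagger=t_k'+D^{1/4}/S'$. We maintain $|P|\le CK$ and the following two properties.
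\begin{itemize}
\item[(I1)] Outside the middle halves of the blocks with a turn, $S/2\le s(\hat L)\le2.5S'$ and $\hat L\in\cC_{\hat\epsilon}$, where $\hat\epsilon\le\epsilon-D^{-1/8}+CD^{-1/4}$. In those halves, outside the gaps $G_k'$, $0.6S'\le s(\hat L)\le2.5S'$ and $\hat L\in\cC_{1/200}$. In the gaps, $|\hat L|\le(2N_*+3)S'$.
\item[(I2)] For each completed turn, $1/3\le|v_1^u/v_2^u|\le3$ at $t_k^\dagger$. For a turn under construction, the upper bound holds.
\end{itemize}
By Lemma \ref{hyp}, restarted at each $t_k^\dagger$, these properties imply
\begin{equation}\label{grow}
|v^u(t)|\geq e^{-CD^{1/4}}e^{S(t-t')/4}|v^u(t')|,\qquad\tau_M\le t'\le t\le T .
\end{equation}
Every material vector in $\cV$ at $\tau_M$ is within an angle $e^{-cK}$ of $v^u$ at $\tau_0'$. So Lemma \ref{angle} and (I1) give \eqref{adm}.

Let $J$ be the current block. Let $J^\sharp$ be the interval from $\tau_M$ to a quarter of a block past the end of $J$. Let $v^s$ be the material vector equal to $(1,0)$ at the right end of $J^\sharp$. Both $v^u$ and $v^s$ are updated after each application of Proposition \ref{amp}.

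\emph{Step 1: acceleration.} On $J^\sharp$, Lemma \ref{hyp} gives $v^u\in\cV_{\hat\epsilon+\beta}$ and $v^s\in\cH_{\hat\epsilon+\beta}$, where $\beta=C(K/S+\|E\|_{L^1(W)})\le CD^{-1/4}$. Take
$$v_\pm=v^s\mp\lambda v^u,\qquad\varrho(t)=\lambda|v^u(t)|/|v^s(t)|,$$
for those $\lambda>0$ such that $\varrho\in[1/10,10]$ at some time in $J$. We have $\varrho\le e^{-cK}$ at $\tau_M$, and $\varrho\geq e^{cK}$ at the right end of $J^\sharp$. By \eqref{grow} and Lemma \ref{angle},
\begin{equation}\label{par}
\angle(v_\pm,v^u)\le e^{-cK}\quad\text{after }J^\sharp,
\end{equation}
and there $|v_\pm|/|v^u|$ varies by a bounded factor. On $J^\sharp$ we have $|v_\pm|\approx|v^s|+\lambda|v^u|$. The integral of $s(\hat L)$ from $\tau_M$ to the end of $J$ is at most $6K$, because the earlier blocks have not yet been accelerated. So these pairs are admissible.

The measure $d\lambda/(\pi\lambda)$ on this range of $\lambda$ has mass $\nu\in[1,CK]$. Proposition \ref{amp} adds $(A/\nu)\int\Pi\,d\lambda/(\pi\lambda)$ to $L$. We repeat until the numbers $A/\nu$ add up to $S'+O(A)$.

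By Lemma \ref{pair}, on $J^\sharp$ the principal part of the integral lies in $\cC_{\hat\epsilon+\beta}$, and its $s$ equals
$$(1+O(\epsilon))\,\frac1\pi\int\frac{2\varrho}{1+\varrho^2}\frac{d\lambda}{\lambda},$$
with an absolute constant. This is at most $1.1$ everywhere and at least $0.8$ on $J$. It equals $(1+O(\epsilon))\mathbf 1_J+O(e^{-S\,\mathrm{dist}(t,\partial J)/2})$. So at any time at most two blocks contribute more than $e^{-cK}$. By convexity and the observation after \eqref{cone}, each application raises $\hat\epsilon$ by at most
\begin{equation}\label{eps}
C\beta\,(A/\nu)\big/\min_{J^\sharp}s(\hat L).
\end{equation}
The total is at most $CD^{-1/4}$, and (I1) is preserved.

By Lemma \ref{pair} again, $U_--U_+\approx\int_{\tau_M}^t\varrho/(1+\varrho^2)$ on $J^\sharp$. Later it changes only by a bounded factor and an error $e^{-cK}$. Hence the remainders total at most $CK$. They never raise $\Omega$ by more than $e^{-cK}$, and after $J$ they lower it by at least $cK$. Principal parts are symmetric and do not change $\Omega$.

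\emph{Step 2: insertion of a turn.} Suppose that the midpoint of $J$ is $t_k'$. After Step 1,
$$\|L-S'H\|_{L^1(G_k')}\le C\Lambda(\epsilon+\Gamma^{-3/2})+o(1),$$
with an absolute $C$. Identify $G_k'$ with $[-\Lambda,\Lambda]$ through $S'(t-t_k')$. In the $i$-th application of Proposition \ref{amp}, use the measure $\pi_N$ of Lemma \ref{turn} with $N=iA/S'$. Move each prescribed direction by at most a small absolute angle $\kappa$, so that it makes an angle at least $\kappa/4$ with both $v^u$ and $v^s$.

On $G_k'$ this is Euler's scheme for \eqref{control}, whose right side is Lipschitz on bounded sets of $L^1$, and $U_\pm=1+O(h)$. So, once $\kappa$, $\epsilon$, $1/\Gamma$ and $1/D$ are small, the conclusions of Lemma \ref{turn} hold with $1/10$ replaced by $1/5$ and the bound on the angle doubled.

Consider $J^\sharp$ outside the gap. By transversality to $v^u$ and $v^s$, and Lemma \ref{hyp}, the vectors $v_\pm$ grow exponentially away from the gap in both time directions. Their mutual angle is thus at most $Ce^{-S|t-t_k'|/2}$. So \eqref{par} holds and the pairs are admissible. The remainders total $O(1)$, and the principal parts are tails outside the middle half of $J$. In the middle half, outside the gap, Lemma \ref{turn}(i) and Lemma \ref{hyp} bound the sum of the principal parts by $C\epsilon_1S'$, with an absolute $C$. This preserves (I1) if $\epsilon_1$ is small.

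Each application moves the unit vector $v^u/|v^u|$ at $t_k^\dagger$ by at most $AQ$. It starts in the upper half of $\cV_{1/5}$. If we went on to $N=N_*$, it would end in the lower half, by Lemma \ref{turn}(ii). Hence there is a first application after which $|v_1^u/v_2^u|\in[1/2,2]$ at $t_k^\dagger$. We stop there.

\emph{Step 3: completed turns survive.} Apply Lemma \ref{angle} to $v^u$ across one application of Proposition \ref{amp}, at the time $t_l^\dagger$ of a completed turn. By \eqref{grow}, the contribution of $J^\sharp$ to $\varpi(t_l^\dagger)$ is at most $Ae^{-cK}$. The same holds for the contribution of $A\bar\Pi$ after $J^\sharp$, by \eqref{par} and the identity $|v^\perp\cdot\Sigma(v')v|=|v|^2\sin^2\angle(v,v')$. The error term contributes at most $A^{3/2}Q$. The sum over all applications is $o(1)$, so (I2) persists.

\emph{Step 4: the new configuration.} When all blocks have been treated, put $\tilde L'=\hat L+P$. Then (C2) follows from (I1), the lower bound on the strain in Step 1, and $CD^{-1/4}\le D^{-1/8}-D'^{-1/8}$. With absolute constants $C$,
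$$\int_0^{\tau_0'}|L|+\int_{\tau_0'}^{\tau_M'}|L-S'H|\le CD+C(\epsilon+\Gamma^{-3/2})D'+o(D)\le K'/2,$$
which is (C1).

At $t_k^\dagger$, both $v^u$ and the material vector horizontal at $\tau_k'$ lie in $\cH_3$. By Lemma \ref{hyp}, their angle at the right end of $G_k'$ is at most $Ce^{-D^{1/4}/2}$. There $v^u$ is within $e^{-cK}$ of the material vector vertical at $\tau_{k-1}'$. This gives (C3). Finally, \eqref{Om} follows from the estimates of the remainders in Steps 1 and 2.
\end{proof}

\begin{lemma}\label{start}
For all large $D$ there is a $\Gamma D$-configuration with $\Omega(\tilde L)\le0$ on its interval $W'$. Its data lie in $C_c^\infty$, and their $L^2$ norm can be prescribed to be small in advance.
\end{lemma}
\begin{proof}
Take divergence-free $C_c^\infty$ data of small $L^2$ norm with $\nabla u_0(0)=H$ and $b_0(0)=(1,1)$, and let $X(0)=0$. Put $\tau_M=0$ and $W=[0,K/S]$. For large $D$, on $W$ we have \eqref{B}, $L\in\cC_{\epsilon/4}$ and $1/2\le s(L)\le2$.

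Here the cost is irrelevant, so we use Lemma \ref{wave} in place of Proposition \ref{amp}. Approximate $\bar\Pi$ by a finite average, and add its waves one at a time, along the material vectors with the given values at $t_*$. By Lemma \ref{angle}, this adds $A\bar\Pi+O(A^2Q^2)$ to $L$.

Carry out Step 1 of the last proof with $J=J^\sharp=W$, until the total $N=\sum A/\nu$ reaches $S$. Along the way $s(\hat L)\approx1+N$ on $W$ and $|P|\le C|W|N$. So we may take $\beta=C|W|$. By \eqref{eps}, $\hat\epsilon$ grows by at most $C|W|\log S=o(1)$. We obtain the conditions of (C2) on $W$, with $\Omega(\tilde L)\le C$.

The proof of Proposition \ref{renew} used the times before $\tau_M$ only for Proposition \ref{amp} and to bound $\int_0^{\tau_M}|L|$. It therefore applies and gives the required configuration.
\end{proof}

We can now complete the construction.

\begin{proof}[Proof of Theorem \ref{Th1}]
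Start from Lemma \ref{start} and iterate Proposition \ref{renew}. This gives $D_n$-configurations $(u^n,b^n)$ with $D_{n+1}=\Gamma D_n$. The intervals $[\tau_0^n,T^n]$ are nested and shrink to a time $T_*$.

The costs are summable, and we choose the errors $\varsigma$ of all the steps to be summable with small sum. Then $u_0^n\to u_0$ in $B^1_{\infty,1}\cap H^1$. The supports of the increments shrink to a point, so $u_0$ is smooth outside that point. By \eqref{close}, $(u^n,b^n)$ converges in $C([0,T_*];H^1\cap L^\infty)$ to a solution $(u,b)$ with data $(u_0,b_0)$.

Fix $n$. On $[0,\tau_0^n]$ the changes of $L$ made by all later steps are summable in $L^2$, and each of these steps has $\|\nabla w\|_{L^\infty}\le1$. By \eqref{lip}, the gradients $\nabla u^{n'}$, $n'\geq n$, are bounded in $L^2(0,\tau_0^n;L^\infty)$. Lemma \ref{besov} gives uniform Besov bounds on this interval, and these pass to the limit. Continuity of $u$ in $B^1_{\infty,1}$ follows from \eqref{vort} and the transport theory in \cite[Chapter 3]{BCD}. Since $\nabla u,\nabla b\in L^1(0,\tau_0^n;L^\infty)$, the $L^2$ energy estimate gives uniqueness. As $\tau_0^n\to T_*$, the solution has the stated regularity.

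Let $W_n^\flat$ be the first quarter of the interval $W$ of the $n$-th configuration. It lies before $T_*$. Its length and its distance to $T_*$ are both comparable to $D_n^{-1/2}$. By \eqref{Om} and $\|E\|_{L^2}\le1$, for large $n$,
\begin{equation}\label{low}
\int_{W_n^\flat}\|\omega^n\|_{L^\infty}\,dt\geq\int_{W_n^\flat}|\Omega(L)|\,dt\geq cD_n^{1/2}.
\end{equation}
The left side is lower semicontinuous under convergence of the vorticity in $C_tL^2$. Once the $n$-th configuration has been built, we choose all later errors $\varsigma$ so small that $\omega$ satisfies \eqref{low} with $c/2$. Then $\int_0^{T_*}\|\omega\|_{L^\infty}=\infty$, and
$$\|\omega(t)\|_{L^\infty}\geq cD_n\geq c(T_*-t)^{-2}\quad\text{for some }t\in W_n^\flat .$$
By \eqref{vort},
\begin{equation}\label{max}
\|\omega(t)\|_{L^\infty}\le\|\omega_0\|_{L^\infty}+\|b\|_{L^\infty L^\infty}\int_0^t\|\nabla j\|_{L^\infty}\,dt' .
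\end{equation}
Since $b$ is bounded, $\int_0^{T_*}\|\nabla j\|_{L^\infty}=\infty$.

Finally, the data have $L^2$ norm as small as we wish. The symmetry $(u,b)\mapsto\lambda(u,b)(\lambda x,\lambda^2t)$ preserves this norm. As $\lambda\to0$, it sends the $B^1_{\infty,1}$ norm and the homogeneous Sobolev norms of positive order to zero. Taking $\lambda$ small completes the proof.
\end{proof}

\section{The proof of Theorem \ref{Th2}}\label{s4}

Take the configurations $(u^n,b^n)$ of the preceding proof, rescaled in the same way. Their data $(u_0^n,b_0)$ are smooth and supported in a fixed ball, and $u_0^n\to u_0$ in $B^1_{\infty,1}$. The solutions are smooth on $[0,T^n]\supset[0,T_*]$. By \eqref{low}, $\int_0^{T_*}\|\omega^n\|_{L^\infty}\to\infty$. The norms $\|\omega_0^n\|_{L^\infty}$ and $\|b^n\|_{L^\infty(0,T_*;L^\infty)}$ are bounded, so \eqref{max} gives $\int_0^{T_*}\|\nabla j^n\|_{L^\infty}\to\infty$. \qed

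\end{document}
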